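\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\foc}{foc}
\DeclareMathOperator{\rank}{rank}

\title{Morita and derived equivalences between blocks\\ over a ramified $p$-adic ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

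\begin{abstract}
We show that two blocks of finite groups which are Morita equivalent, derived equivalent or stably equivalent of Morita type over a ramified $p$-adic ring $\OO$ are equivalent in the same sense over the Witt vectors of its residue field. As a corollary, neither the Morita classification of blocks nor Brou\'e's abelian defect group conjecture depends on the choice of $\OO$, and derived equivalences can be chosen to respect the Galois action on $p$-power roots of unity.
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, let $W=W(k)$ be its ring of Witt vectors, and let $\OO$ be any complete discrete valuation ring of characteristic zero with residue field $k$. Then $\OO$ is a finite totally ramified extension of $W$. For a finite group $G$, the blocks of $\OO G$ are the algebras $B_\OO=\OO\otimes_W B$, where $B$ is a block of $WG$. Our main result says that ramification creates no new equivalences between blocks.

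\begin{thm}\label{main}
Let $B$ be a block of $WG$ and $B'$ a block of $WG'$, for finite groups $G$ and $G'$. Let $X$ be one of the following:
\begin{enumerate}
\item an invertible $B_\OO$-$B'_\OO$-bimodule;
\item a two-sided tilting complex of $B_\OO$-$B'_\OO$-bimodules;
\item a $B_\OO$-$B'_\OO$-bimodule inducing a stable equivalence of Morita type.
\end{enumerate}
Then there is an object $X_0$ of the same kind for $B$ and $B'$ such that $k\otimes_W X_0\cong k\otimes_\OO X$.
\end{thm}

\begin{corollary}\label{cor}
\begin{enumerate}
\item Two blocks are Morita equivalent, respectively derived equivalent, over $\OO$ if and only if they are so over $W(\Fbar)$. In particular, if a block is derived equivalent to its Brauer correspondent over one ring $\OO$, then this holds over $W(\Fbar)$ and all its extensions.
\item If $B_\OO$ and $B'_\OO$ are derived equivalent, then there is a perfect isometry between them which commutes with $\Gal(\Q(\zeta_m)/\Q(\zeta_{m_{p'}}))$, where $m=|G||G'|$.
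\item Let $D$ be a defect group of $B$ and $\foc(B)\leq D$ its focal subgroup. Then $\Pic(B_\OO)$ is the product of $\Pic(B)$ and a normal subgroup isomorphic to $\Hom(D/\foc(B),\OO^\times)$. For odd $p$ the product is semidirect.
\end{enumerate}
\end{corollary}

Equivalences between blocks are usually constructed over a ring containing many roots of unity. Questions of rationality, and the recent work on Donovan's conjecture, call for an unramified ring instead (see the discussion of the choice of $\OO$ in \cite{EEL}, and the conventions of \cite{EEKLS}). It is therefore a basic question whether the two settings give the same equivalence classes. For general orders they do not (Remark \ref{example}). For blocks, a positive answer is known for splendid equivalences \cite{Ric96} and for bimodules with endopermutation source \cite{KL}. But no theorem places an arbitrary equivalence in one of these classes (cf.\ \cite{LM}), and we know of no earlier answer in general.

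Kessar and Linckelmann \cite{KL} proposed that Brou\'e's conjecture should hold over arbitrary complete discrete valuation rings, and related this to Navarro's Galois refinement \cite{Nav04} of the Alperin--McKay conjecture. Corollary \ref{cor} shows that, for derived equivalences, the ramified part of their proposal follows from the usual form of the conjecture, block by block. It also removes the hypothesis on the field of fractions from the main theorem of \cite{Eis}.

Our strategy is taken from Eisele's paper \cite{Eis} on quaternion blocks. There a lift is determined by its reduction and by the position of its center in the Wedderburn decomposition. A discrepancy between two such positions is removed by a self-isometry, and the result is transferred along tilting complexes. We apply this scheme to a bimodule and its Galois conjugates, for arbitrary blocks. The steps are as follows.
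\begin{enumerate}
\item An invertible bimodule is determined by its reduction and by the bijection it induces on Wedderburn components. We find all such bijections for the lifts of the identity bimodule: they are the twists by linear characters of $D/\foc(B)$ in the sense of Brou\'e and Puig \cite{BP} (Theorem \ref{kernel}). These twists were realized by automorphisms in \cite{Lin}. That paper also treats automorphisms which are trivial modulo $1-\zeta_p$, using Weiss's theorem \cite{Wei} and arguments from \cite{HK}. We need all automorphisms which are trivial modulo the maximal ideal. We handle them by reducing to central units in blocks of centralizers.
\item The Galois conjugates of an invertible bimodule all have the same reduction, so they differ by such twists. A determinant shows that one further twist makes the bimodule Galois-stable. (Normalizing a lift by its determinant is a classical device.) A Galois-stable bimodule descends because it has no self-extensions.
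\item Rickard's lifting theorem for tilting complexes reduces the derived case to the second step. For this we have to allow one of the two algebras to be an order that is not a block.
\end{enumerate}
The classification of finite simple groups is not used. Two questions are left untouched: which equivalences over $k$ lift at all, and when an equivalence between a block and its Brauer correspondent descends further from $W(\Fbar)$ to $\Z_p$.

\section{Generalities on lattices and blocks}

In this section we collect the tools needed later. We write $\pi$ for a uniformizer of $\OO$, and $K$ and $K_0$ for the fields of fractions of $\OO$ and $W$. A bar denotes reduction to $k$. We often use that idempotents of an order which are congruent modulo $\pi$ are conjugate. We also use the Noether--Deuring theorem: lattices which become isomorphic over a finite extension of $\OO$ are isomorphic.

\begin{lemma}[Unique lifting]\label{unique}
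Let $L$ and $L'$ be lattices over an $\OO$-order with $K\otimes L\cong K\otimes L'$. Assume that $\End(L)\to\End(\bar L)$ is onto. Then every isomorphism $\bar L\to\bar L'$ lifts to an isomorphism $L\to L'$.
\end{lemma}
\begin{proof}
Suppose $\bar L\cong\bar L'$. The map $k\otimes\Hom(L,L')\to\Hom(\bar L,\bar L')$ is injective, and
\[
\rank\Hom(L,L')=\rank\End(L)=\dim\End(\bar L)=\dim\Hom(\bar L,\bar L').
\]
So it is bijective. Any lift of an isomorphism is an isomorphism by Nakayama's lemma.
\end{proof}

Suppose that $K/K_0$ is Galois with group $\Gamma$, and let $\Lambda$ be a $W$-order. For a $\Lambda_\OO$-lattice $L$ and $\gamma\in\Gamma$ we obtain a lattice ${}^\gamma L$ by applying $\gamma$ to the matrices by which the elements of $\Lambda$ act. Since $\Gamma$ acts trivially on $k$, the lattices $L$ and ${}^\gamma L$ have the same reduction.

\begin{lemma}[Descent of rigid lattices]\label{descent}
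Assume that $\Ext^1_{\Lambda_\OO}(L,L)=0$ and that ${}^\gamma L\cong L$ for all $\gamma\in\Gamma$. Then $L\cong\OO\otimes_W L_0$ for some $\Lambda$-lattice $L_0$.
\end{lemma}
\begin{proof}
Let $L_1$ be $L$ regarded as a $\Lambda$-lattice, and put $d=|\Gamma|$. Since $\OO=W[\pi]$, we have
\[
\OO\otimes_W\OO\cong\OO[t]\Big/\prod_{\gamma\in\Gamma}(t-\gamma(\pi)).
\]
The partial products define a filtration of this ring. It induces a filtration of $\OO\otimes_WL_1=(\OO\otimes_W\OO)\otimes_\OO L$ whose factors are the ${}^\gamma L$. By our assumptions, $\OO\otimes_WL_1\cong L^{\oplus d}$.

Put $E=\End_\Lambda(L_1)$, and let $\varepsilon'\in\OO\otimes_WE$ be the projection onto one copy of $L$. The rings $E$ and $\OO\otimes_WE$ have the same reduction, so there is an idempotent $\varepsilon\in E$ with $\varepsilon\equiv\varepsilon'$ modulo $\pi$. Then $\varepsilon$ and $\varepsilon'$ are conjugate, and we take $L_0=\varepsilon L_1$.
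\end{proof}

\begin{remark}[Standard facts on blocks]\label{facts}
For (1)--(3) see \cite{BP} and \cite[\S\S40--44]{The}.
\begin{enumerate}
\item Let $U\leq G$ be a $p$-subgroup. The reduction map $(\OO G)^U\to(kG)^U$ and the Brauer homomorphism $\Br_U:(\OO G)^U\to kC_G(U)$ are onto. Let $e$ be a block idempotent of $kC_G(U)$. For each $V\leq U$ there is a unique Brauer pair $(V,e_V)\leq(U,e)$, and this inclusion is transitive. We call an idempotent $f\in(\OO G)^U$ \emph{adapted} to $(U,e)$ if $\Br_V(f)e_V=\Br_V(f)$ for all $V\leq U$. Every primitive idempotent $j$ of $(\OO G)^U$ with $\Br_U(j)e\neq0$ is adapted to $(U,e)$.
\item If $U=\langle x\rangle$ and $j\in(\OO G)^U$ is an idempotent with $\Br_U(j)=0$, then $\chi(xj)=0$ for every character $\chi$ of $G$.
\item For a block $B$ of $WG$ we fix a defect group $D$ and a source idempotent $i\in B^D$. It remains a source idempotent of $B_\OO$, and it is adapted to a maximal Brauer pair $(D,e_D)$. Every Brauer pair of $B$ is conjugate to some $(U,e_U)\leq(D,e_D)$. There is a simple $\bar B$-module $S$ with $p\nmid\dim iS$.
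\item The focal subgroup $\foc(B)$ is generated by the elements $u^{-1}\,{}^gu$, where $u$ and ${}^gu$ lie in $D$ and ${}^ge_{\langle u\rangle}=e_{\langle{}^gu\rangle}$. We put
\[
\XX=\Hom(D/\foc(B),\OO^\times).
\]
Transfer along a characteristic biset shows that $\foc(B)/[D,D]$ is a direct factor of $D/[D,D]$ (see \cite[Proposition 5.5]{BLO} and \cite{DGPS}). Hence $\XX$ is a direct factor of $\Hom(D,\OO^\times)$.
\item The reductions of $WG$-lattices generate the Grothendieck group $G_0(kG)$ \cite[Theorem 33]{Ser}. By (3), there is therefore a $B$-lattice $L$ with $p\nmid\rank iL$.
\item We have $H\!H^1(B_\OO)=0$. Indeed, this is a summand of $H^1(G,\OO G)=\bigoplus_g\Hom(C_G(g),\OO)=0$, where $G$ acts by conjugation and $g$ runs over class representatives.
\end{enumerate}
\end{remark}

For a $B_\OO$-lattice $L$ we denote by $\theta_L$ the character of the $\OO D$-lattice $iL$. Thus $\theta_L(u)$ is the trace of $ui$ on $L$. Since $\theta_L(u)\equiv\rank iL$ modulo $\pi$, the character $\theta_L$ vanishes nowhere if $p\nmid\rank iL$.

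\section{Central units of order $p$}

The result of this section is a version for blocks of the Berman--Higman theorem on torsion units; see \cite{Rob} for related results. We include a proof of the form that we need.

\begin{prop}\label{berman}
Assume that $\OO$ contains the roots of unity of orders $p$ and $|G|$. Let $A$ be a block of $\OO G$, and let $c\in Z(A)$ satisfy $c^p=1_A$ and $c\equiv1_A$ modulo $\pi A$. Then $c=\zeta1_A$ for some $p$-th root of unity $\zeta$.
\end{prop}
\begin{proof}
Let $c$ act as the scalar $\zeta_\chi$ in the representation $\chi\in\Irr(A)$, and put $\mathbf Z=\operatorname{diag}(\zeta_\chi)$. Let $\mathbf D$ be the decomposition matrix and $\mathbf C=\mathbf D^\top\mathbf D$ the Cartan matrix of $A$. We consider
\begin{equation}
\mathbf N=\mathbf C^{-1}\mathbf D^\top\mathbf Z\mathbf D .
\end{equation}

For an irreducible Brauer character $\varphi$ of $A$, let $e_\varphi\in A$ be a corresponding primitive idempotent, and let $\varphi^0$ be the extension of $\varphi$ by zero to $G$. Then $\varphi^0=\sum_\chi(\mathbf C^{-1}\mathbf D^\top)_{\varphi\chi}\,\chi$ and $\chi(ce_\psi)=\zeta_\chi\mathbf D_{\chi\psi}$. Hence
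\[
\varphi^0(ce_\psi)=\mathbf N_{\varphi\psi}\qquad\text{and}\qquad\varphi^0(e_\psi)=\delta_{\varphi\psi}.
\]
As $\varphi^0$ is $\OO$-valued on $\OO G$, the matrix $\mathbf N$ has entries in $\OO$ and is congruent to the identity modulo $\pi$. Its entries also lie in $\Z[\frac1p,\zeta_p]$, because $\det\mathbf C$ is a power of $p$. Only one prime of $\Z[\zeta_p]$ lies above $p$, so $\det\mathbf N$ is a non-zero element of $\Z[\zeta_p]$.

Let $\mathbf P=\mathbf D\mathbf C^{-1}\mathbf D^\top$ be the orthogonal projection onto the complex column space $\mathcal V$ of $\mathbf D$. Under any embedding $\Q(\zeta_p)\to\mathbb C$, the matrix $\mathbf Z$ is unitary and $\mathbf N$ represents $\mathbf P\mathbf Z|_{\mathcal V}$. This map does not increase lengths, so $|\det\mathbf N|\leq1$. The product of these absolute values over all embeddings is a positive integer, so each of them equals $1$. Thus $\mathbf P\mathbf Z|_{\mathcal V}$ is an isometry. This forces $\mathbf Z\mathcal V=\mathcal V$, and hence $\mathbf Z$ commutes with $\mathbf P$.

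It follows that $\zeta_\chi=\zeta_{\chi'}$ whenever $\mathbf P_{\chi\chi'}\neq0$. Now $\mathbf P_{\chi\chi'}=|G|^{-1}\sum_g\chi(g)\chi'(g^{-1})$, summed over the $p$-regular elements $g$. The graph on $\Irr(A)$ defined by the non-vanishing of these sums is connected \cite[Theorem 3.19]{Nav98}. So $\zeta_\chi$ is constant.
\end{proof}

\section{The lifts of the identity bimodule}

In this section we determine all lifts to $\OO$ of the bimodule $\bar B$. We write $R=\OO G$. The first lemma moves a deformation of a $p$-element into the group ring of its centralizer.

\begin{lemma}\label{slice}
Let $U=\langle u\rangle\neq1$ be a $p$-subgroup of $G$, and put $V=\langle u^p\rangle$ and $C=C_G(U)$. Let $\hat e$ be a central idempotent of $\OO C$, and put $E=\hat eR^V\hat e$. Assume that $y\in u\hat e+\pi E$ satisfies $y^p=u^p\hat e$. Then $w^{-1}yw\in\OO C\hat e$ for some $w\in\hat e+\pi E$, the inverse being taken in $E$.
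\end{lemma}
\begin{proof}
We have $E=\OO C\hat e\oplus F$ as $\OO C\hat e$-bimodules, where $F=\hat e\,(\OO[G\setminus C])^V\hat e$. The stabilizer in $U$ of an element of $G\setminus C$ lies in $V$. Hence $U/V$ permutes the $V$-orbit sums of these elements freely, and the summand $F$ is a free $\OO[U/V]$-module under conjugation.

Suppose that $y=y_0+\pi^mt$ with $y_0\in\OO C\hat e$, $t\in F$ and $m\geq1$. This holds for $m=1$. Since $y_0\equiv u\hat e$ modulo $\pi$, we get
\begin{equation}
u^p\hat e=y^p\equiv y_0^p+\pi^m\Big(\sum_{r=0}^{p-1}u^r(tu^{-1})u^{-r}\Big)u^p\pmod{\pi^{m+1}E}.
\end{equation}
Comparing components in $F$ shows that the sum in brackets lies in $\pi F$. As $\bar F$ is free over $k[U/V]$, there is an $s\in F$ with $tu^{-1}\equiv s-usu^{-1}$ modulo $\pi$. Therefore
\[
(\hat e+\pi^ms)^{-1}\,y\,(\hat e+\pi^ms)\equiv y+\pi^m(us-su)\equiv y_0\pmod{\pi^{m+1}E}.
\]
This conjugate of $y$ still satisfies the hypotheses, since $u^p\hat e$ is central in $E$. We repeat the step with $m+1$ in place of $m$. The product of the conjugating elements converges to the required $w$.
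\end{proof}

\begin{prop}[Local scalars]\label{local}
Assume that $\OO$ contains the $|G|$-th roots of unity. Let $\alpha$ be an $\OO$-algebra automorphism of $R$ which is the identity modulo $\pi$. Let $(U,e)$ be a Brauer pair with $U$ cyclic. Then there is a homomorphism $\lambda_{U,e}:U\to\OO^\times$ such that
\begin{equation}\label{eq:local}
\chi(\alpha(xf))=\lambda_{U,e}(x)\,\chi(xf)
\end{equation}
for all characters $\chi$ of $G$, all $x\in U$ and all idempotents $f$ adapted to $(U,e)$.
\end{prop}
\begin{proof}
We use induction on $|U|$. For $U=1$ the claim holds because $\alpha(f)$ is conjugate to $f$. Let $U=\langle u\rangle\neq1$, $V=\langle u^p\rangle$ and $C=C_G(U)$. Extend $\lambda_{V,e_V}$ to a homomorphism $\mu:U\to\OO^\times$. The values of $\mu$ are congruent to $1$ modulo $\pi$.

Let $\hat e\in\OO C$ be the block idempotent lifting $e$, and decompose it into orthogonal primitive idempotents of $R^U$. Let $f_0$ be the sum of those not killed by $\Br_U$, and put $f_1=\hat e-f_0$. Then $\Br_U(f_0)=e$, and $f_0$ is adapted to $(U,e)$, hence to $(V,e_V)$.

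\emph{Step 1: normalizing $\alpha$ on $V$.} Put $\rho(x)=\mu(x)^{-1}\alpha(xf_0)$ for $x\in V$. Consider the $R$-$\OO V$-bimodules $Rf_0$ and $R\alpha(f_0)$, on which $x\in V$ acts by right multiplication with $xf_0$ and $\rho(x)$, respectively. They have the same reduction. By induction $\chi(\rho(x))=\chi(xf_0)$ for all $\chi$ and all $x\in V$, so they are isomorphic over $K$. The endomorphisms of $Rf_0$ are given by $f_0R^Vf_0$, which maps onto the corresponding ring over $k$.

By Lemma \ref{unique} the identity map of the reduction lifts. So there is an $a\in f_0R\alpha(f_0)$ with $a\equiv f_0$ modulo $\pi$ and $xf_0\,a=a\,\rho(x)$ for all $x\in V$. The element $a+(1-f_0)(1-\alpha(f_0))$ lies in $1+\pi R$ and conjugates $\rho(x)$ to $xf_0$. Composing $\alpha$ with this inner automorphism affects neither the hypothesis nor \eqref{eq:local}. We may therefore assume that
\[
\alpha(xf_0)=\mu(x)\,xf_0\qquad\text{for all }x\in V.
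\]
In particular $\alpha(f_0)=f_0$.

\emph{Step 2: passing to the centralizer.} Put
\begin{equation}
y=\mu(u)^{-1}\alpha(uf_0)+uf_1\in\hat eR\hat e .
\end{equation}
Then $y\equiv u\hat e$ modulo $\pi$ and $y^p=u^p\hat e$. In particular $y$ commutes with $u^p$, so it lies in $E=\hat eR^V\hat e$. By Lemma \ref{slice} there is a $w\in\hat e+\pi E$ with $w^{-1}yw=uc$, where $c\in\OO C\hat e$. We have $c^p=\hat e$ and $c\equiv\hat e$ modulo $\pi$.

\emph{Step 3: $c$ is a scalar.} Let $b\in f_0R^Uf_0$. Then $\alpha(b)$ lies in $f_0Rf_0$ and commutes with $\alpha(uf_0)$, hence with $y$. So $w^{-1}\alpha(b)w$ commutes with $uc$. The projection $R\to\OO C$ along $\OO[G\setminus C]$ is a homomorphism of $\OO C$-bimodules. It therefore maps $w^{-1}\alpha(b)w$ to an element of $\OO C\hat e$ which commutes with $c$, and this element reduces to $\Br_U(b)$.

Since $\Br_U(f_0R^Uf_0)=kCe$, Nakayama's lemma shows that $c$ is central in $\OO C\hat e$. By Proposition \ref{berman} we have $c=\zeta\hat e$ with $\zeta^p=1$. Define $\lambda_{U,e}$ by $\lambda_{U,e}(u)=\zeta\mu(u)$. It extends $\lambda_{V,e_V}$.

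\emph{Step 4: proof of \eqref{eq:local}.} For $x\in V$ it holds by induction. Let $x=u^n$ generate $U$. Decomposing $f$, it suffices to treat a primitive idempotent $j$ of $R^U$ with $\Br_U(j)\in kCe$. If $\Br_U(j)=0$, then both sides vanish by Remark \ref{facts}(2), applied to $\chi$ and $\chi\circ\alpha$.

Otherwise $j$ is conjugate in $R^U$ to a summand of $f_0$, because $\Br_U(f_0)=e$. So we may assume $j\in f_0R^Uf_0$. By Step 3, the idempotent $j'=w^{-1}\alpha(j)w$ commutes with $\zeta u\hat e$, so it lies in $R^U$. It is congruent to $j$, and hence conjugate to $j$ in $R^U$. Finally
\[
\alpha(xj)=\mu(x)\,y^n\alpha(j)=\lambda_{U,e}(x)\,w\,xj'\,w^{-1},
\]
and thus $\chi(\alpha(xj))=\lambda_{U,e}(x)\chi(xj')=\lambda_{U,e}(x)\chi(xj)$.
\end{proof}

We now allow $\OO$ to be arbitrary again.

\begin{thm}\label{kernel}
Let $M$ be a $B_\OO$-$B_\OO$-bimodule which is a lattice and satisfies $\bar M\cong\bar B$. Then $M$ is invertible, and there is a unique $\lambda\in\XX$ such that
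\begin{equation}\label{eq:twist}
\theta_{M\otimes L}=\lambda\,\theta_L\qquad\text{for all $B_\OO$-lattices }L.
\end{equation}
The assignment $M\mapsto\lambda$ is an isomorphism from the kernel of $\Pic(B_\OO)\to\Pic(\bar B)$ onto $\XX$.
\end{thm}
\begin{proof}
Choose $m\in M$ lifting $1\in\bar B$. Then $m$ is a free generator of $M$ as a right module. The equation $am=m\alpha(a)$ defines an automorphism $\alpha$ of $B_\OO$ which is the identity modulo $\pi$. So $M$ is invertible, and $M\otimes-$ sends a character $\chi$ to $\chi\circ\alpha$. We extend $\alpha$ to $R$ by the identity on the other blocks.

By Remark \ref{facts}(5) there is a $B_\OO$-lattice $L_1$ for which $n=\rank iL_1$ is prime to $p$. Then \eqref{eq:twist} forces $\lambda=\theta_{M\otimes L_1}/\theta_{L_1}$, and we take this as the definition of a function $\lambda:D\to\OO^\times$. To prove that $\lambda\in\XX$, that \eqref{eq:twist} holds, and that $\lambda=1$ implies $M\cong B_\OO$, we may enlarge $\OO$ so that Proposition \ref{local} applies.

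For every cyclic $U\leq D$, the idempotent $i$ is adapted to $(U,e_U)$. Taking $f=i$ in \eqref{eq:local} shows that $\lambda|_U=\lambda_{U,e_U}$ and that \eqref{eq:twist} holds. Taking determinants on each cyclic subgroup gives
\[
\lambda^n=\det\theta_{M\otimes L_1}\cdot(\det\theta_{L_1})^{-1}.
\]
The values of $\lambda$ are roots of unity of $p$-power order and $p\nmid n$, so $\lambda$ is a homomorphism.

Let $u$ and $u'={}^gu$ lie in $D$, with ${}^ge_{\langle u\rangle}=e_{\langle u'\rangle}$. Then ${}^gi$ is adapted to $(\langle u'\rangle,e_{\langle u'\rangle})$. If $\chi$ is the character of $L_1$, we obtain
\[
\lambda(u')=\frac{\chi(\alpha(u'\,{}^gi))}{\chi(u'\,{}^gi)}=\frac{\chi(\alpha(ui))}{\chi(ui)}=\lambda(u).
\]
Hence $\lambda\in\XX$. By \eqref{eq:twist}, the map $M\mapsto\lambda$ is a homomorphism.

Suppose that $\lambda=1$, and let $\chi\in\Irr(B_\OO)$. Let $u\in G$ be a $p$-element and $j$ a primitive idempotent of $B_\OO^{\langle u\rangle}$. We claim that $\chi(\alpha(uj))=\chi(uj)$. If $\Br_{\langle u\rangle}(j)=0$, both sides vanish. Otherwise, after conjugating in $G$, we may assume that $u\in D$ and that $j$ is adapted to $(\langle u\rangle,e_{\langle u\rangle})$. Then \eqref{eq:local} gives the claim.

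A $p$-regular element $s\in C_G(u)$ is an $\OO$-linear combination of idempotents of $R^{\langle u\rangle}$. Hence $\chi(\alpha(us))=\chi(us)$, that is, $\chi\circ\alpha=\chi$. So $K\otimes M\cong K\otimes B_\OO$ as bimodules. Since $Z(B_\OO)\to Z(\bar B)$ is onto, Lemma \ref{unique} gives $M\cong B_\OO$. This proves injectivity.

For surjectivity we follow \cite{Lin}, over the original ring $\OO$. By Puig's theorem on hyperfocal subalgebras \cite[Theorem 1.8]{Pui}, the source algebra $A=iB_\OO i$ is graded by $D/Q$, with $ui$ in degree $uQ$. Here $Q\leq\foc(B)$ is the hyperfocal subgroup. Given $\lambda\in\XX$, multiplication by $\lambda(u)$ in degree $uQ$ is an automorphism $\eta$ of $A$ which is the identity modulo $\pi$. The bimodule $B_\OO i\otimes_A{}_\eta A\otimes_AiB_\OO$ reduces to $\bar B$ and satisfies \eqref{eq:twist}.
\end{proof}

We write $B(\lambda)$ for the bimodule corresponding to $\lambda\in\XX$.

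\section{Fixing the Galois action}

In this section we show that the ambiguity described by Theorem \ref{kernel} is no obstacle to descent. For the first result we assume that $K/K_0$ is Galois with group $\Gamma$. Since $i$ is defined over $W$, we have $\theta_{{}^\gamma L}=\gamma\circ\theta_L$. Applying \eqref{eq:twist} to a lattice defined over $W$ as in Remark \ref{facts}(5) then gives
\begin{equation}\label{eq:galois}
{}^\gamma B(\lambda)\cong B(\gamma\circ\lambda).
\end{equation}

\begin{prop}\label{core}
Let $\Lambda$ be a $W$-order, and let $M$ be a $B_\OO$-$\Lambda_\OO$-bimodule which is finitely generated and projective as a right module. Assume the following:
\begin{enumerate}
\item $\Ext^1(M,M)=0$ in the category of bimodules.
\item For each $\gamma\in\Gamma$ there is a $\lambda_\gamma\in\XX$ with ${}^\gamma M\cong B(\lambda_\gamma)\otimes M$.
\item There is a $\Lambda$-lattice $L$ for which $n=\rank_\OO(iM\otimes_\Lambda L)$ is prime to $p$.
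\end{enumerate}
Then $B(\mu)\otimes M\cong\OO\otimes_WM_0$ for some $\mu\in\XX$ and some $B$-$\Lambda$-bimodule $M_0$. In particular $\bar M_0\cong\bar M$.
\end{prop}
\begin{proof}
Put $N=M\otimes_\Lambda L$. As $L$ is defined over $W$, we have ${}^\gamma N\cong B(\lambda_\gamma)\otimes N$, and hence $\gamma\circ\theta_N=\lambda_\gamma\theta_N$. For $\delta=\det\theta_N\in\Hom(D,\OO^\times)$ this gives
\begin{equation}\label{eq:det}
\gamma\circ\delta=\lambda_\gamma^n\,\delta .
\end{equation}
By Remark \ref{facts}(4) there is a homomorphism $r:\Hom(D,\OO^\times)\to\XX$ which is the identity on $\XX$. It commutes with $\Gamma$, since each $\gamma$ acts on both groups by the same power map.

Choose $\mu\in\XX$ with $\mu^n=r(\delta)^{-1}$. Applying $r$ to \eqref{eq:det} and extracting $n$-th roots in the $p$-group $\XX$, we find $(\gamma\circ\mu)\lambda_\gamma=\mu$. By \eqref{eq:galois},
\[
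{}^\gamma(B(\mu)\otimes M)\cong B((\gamma\circ\mu)\lambda_\gamma)\otimes M=B(\mu)\otimes M .
\]
This bimodule has no self-extensions, because $M$ has none. So Lemma \ref{descent} applies to it, for the order $B\otimes_W\Lambda^{\rm op}$.
\end{proof}

\begin{corollary}\label{morita}
Let $\Lambda$ be a $W$-order such that the reductions of $\Lambda$-lattices generate $G_0(\bar\Lambda)$. Let $M$ be an invertible $B_\OO$-$\Lambda_\OO$-bimodule. Then there is an invertible $B$-$\Lambda$-bimodule $M_0$ with $\bar M_0\cong\bar M$.
\end{corollary}
\begin{proof}
Enlarging $\OO$ does not change $\bar M$, so we may assume that $K/K_0$ is Galois. We check the hypotheses of Proposition \ref{core}. First, $\Ext^1(M,M)\cong H\!H^1(B_\OO)=0$. Second, ${}^\gamma M\otimes M^{-1}$ reduces to $\bar B$, so it is some $B(\lambda_\gamma)$ by Theorem \ref{kernel}.

Third, consider the homomorphism $G_0(\bar\Lambda)\to\Z$ given by $[N]\mapsto\dim(i\bar M\otimes_{\bar\Lambda}N)$. It takes a value prime to $p$ on $\bar M^{-1}\otimes S$, where $S$ is as in Remark \ref{facts}(3). It therefore does so on the reduction of some $\Lambda$-lattice.

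The bimodule $M_0$ provided by the proposition is invertible, since it becomes so after the faithfully flat extension $W\to\OO$.
\end{proof}

\begin{remark}\label{example}
The hypothesis on $\Lambda$ cannot be dropped. The order $\Lambda=W[t]/(t^p-1-p)$ is symmetric and reduces to $kC_p$. It becomes isomorphic to $\OO C_p$ as soon as $\OO$ contains a $p$-th root of $1+p$. But $(x+1)^p-1-p$ is an Eisenstein polynomial, so $\Lambda$ is a discrete valuation ring and is not Morita equivalent to $WC_p$. The twist in Proposition \ref{core} is needed as well: by \eqref{eq:galois}, the bimodule $B(\lambda)$ is defined over $W$ only if $\lambda^2=1$.
\end{remark}

\section{Transfer to derived and stable equivalences}

It remains to pass from invertible bimodules to the other two kinds of equivalence, and to change the residue field. As in \cite{Eis}, the tool for the derived case is the following theorem.

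\begin{thm}[{Rickard \cite[Theorem 3.3]{RicLift}}]\label{rickard}
Let $\Lambda$ be an order over a complete discrete valuation ring. Every tilting complex over $\bar\Lambda$ lifts to a tilting complex over $\Lambda$, uniquely up to isomorphism. The endomorphism ring of the lift is an order.
\end{thm}

We also use three standard facts from \cite{RicDer} and \cite{RZ}. A tilting complex whose endomorphism ring is an order reduces to a tilting complex. It is the restriction of a two-sided tilting complex, whose terms can be chosen projective on both sides; we always make this choice. A two-sided tilting complex whose restriction to one side is the regular module is an invertible bimodule.

\begin{prop}[Change of residue field]\label{residue}
Let $A$ and $A'$ be blocks of finite groups over $W_0=W(\Fbar)$. If $W\otimes A$ and $W\otimes A'$ are derived equivalent, respectively Morita equivalent, then so are $A$ and $A'$.
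\end{prop}
\begin{proof}
Let $T$ be a tilting complex over $W\otimes A'$ with endomorphism ring $W\otimes A$. The terms of $\bar T$ are defined over $\Fbar$, and so is the variety of all differentials on these terms. Since $\Hom(\bar T,\bar T[1])=0$, the orbit of $\bar T$ in this variety is open \cite{HS}. It therefore contains an $\Fbar$-point, which is a tilting complex over $\Fbar\otimes A'$. By Theorem \ref{rickard} this complex lifts to a tilting complex $T_0$ over $A'$, and $W\otimes T_0\cong T$. If $T$ is a progenerator, then so is $T_0$.

Put $\Lambda=\End(T_0)$, so that $W\otimes\Lambda\cong W\otimes A$. Isomorphisms $\Lambda\to A$, together with their inverses, are the solutions of a finite system of polynomial equations over $W_0$. This system is solvable in $W/p^N$ for every $N$. Writing it in Witt coordinates, the Nullstellensatz shows that it is solvable in $W_0/p^N$ for every $N$. By Greenberg's theorem \cite{Gre} it is then solvable in $W_0$. Thus $\Lambda\cong A$.
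\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Case (1) is Corollary \ref{morita} with $\Lambda=B'$, which applies by Remark \ref{facts}(5).

In case (2), let $T$ be the restriction of $X$ to $B'_\OO$. By Theorem \ref{rickard}, $\bar T$ lifts to a tilting complex $T_0$ over $B'$, the ring $\Lambda=\End(T_0)$ is a $W$-order, and $\OO\otimes T_0\cong T$. Let $Y$ be a two-sided tilting complex of $\Lambda$-$B'$-bimodules which restricts to $T_0$. Then
\begin{equation}
M=X\otimes_{B'_\OO}(\OO\otimes Y)^{-1}
\end{equation}
restricts on the right to $\Lambda_\OO$. So $M$ is an invertible $B_\OO$-$\Lambda_\OO$-bimodule.

The complex $\bar Y$ induces an isomorphism $G_0(\bar B')\to G_0(\bar\Lambda)$. For a $B'$-lattice $L$, it sends $[\bar L]$ to the alternating sum of the reductions of the terms of $Y\otimes_{B'}L$, and these terms are lattices. Hence $\Lambda$ satisfies the hypothesis of Corollary \ref{morita}. With $M_0$ as in that corollary, $X_0=M_0\otimes_\Lambda Y$ is a two-sided tilting complex, and $\bar X_0\cong\bar M\otimes\bar Y\cong\bar X$.

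In case (3), $X$ is projective on both sides, and its $\OO$-dual $X^*$ satisfies $X\otimes X^*\cong B_\OO$ and $X^*\otimes X\cong B'_\OO$ up to projective bimodules. We may assume that $K/K_0$ is Galois. Projective bimodules are defined over $W$, so we may also assume that $D\neq1$ and that $X$ has no non-zero projective summand. We check the hypotheses of Proposition \ref{core}.

First, $-\otimes X^*$ induces an equivalence between the stable categories of bimodules which are projective on both sides. Hence $\Ext^1(X,X)\cong H\!H^1(B_\OO)=0$.

Second, ${}^\gamma X\otimes X^*$ reduces to the sum of $\bar B$ and a projective bimodule. Over a group ring, a projective summand of the reduction of a lattice lifts to a summand of the lattice. So Theorem \ref{kernel} shows that ${}^\gamma X\otimes X^*$ is the sum of some $B(\lambda_\gamma)$ and a projective bimodule. Tensoring with $X$ and discarding projective summands, the Krull--Schmidt theorem gives ${}^\gamma X\cong B(\lambda_\gamma)\otimes X$.

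Third, let $S$ be as in Remark \ref{facts}(3) and put $N=\bar X^*\otimes S$. Then $\bar X\otimes N\cong S\oplus P$ with $P$ projective. As $iP$ is free over $kD$ and $D\neq1$, the dimension of $i\bar X\otimes N$ is prime to $p$. By Remark \ref{facts}(5), the same holds with $N$ replaced by the reduction of some $B'$-lattice.

We obtain a bimodule $X_0$ with $\OO\otimes X_0\cong B(\mu)\otimes X$, and hence $\bar X_0\cong\bar X$. It is projective on both sides. By the Noether--Deuring theorem, $X_0\otimes X_0^*\cong B$ and $X_0^*\otimes X_0\cong B'$ up to projective bimodules.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) follows from Theorem \ref{main} and Proposition \ref{residue}, since equivalences are preserved by extension of scalars.

For (2), take a two-sided tilting complex $X_0$ over $W$. Over $K_0(\zeta_m)$ it induces a perfect isometry \cite{Bro}. This isometry commutes with $\Gal(K_0(\zeta_m)/K_0)$, because $X_0$ is defined over $K_0$. That group is $\Gal(\Q(\zeta_m)/\Q(\zeta_{m_{p'}}))$.

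For (3), $\Pic(B)$ embeds in $\Pic(B_\OO)$ by the Noether--Deuring theorem. By Theorem \ref{main} the two groups have the same image in $\Pic(\bar B)$. By Theorem \ref{kernel} the kernels of these two maps are $\Hom(D/\foc(B),W^\times)$ and $\Hom(D/\foc(B),\OO^\times)$. The first of these is trivial for odd $p$.
\end{proof}

\end{document}
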